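# The Boltzmann equation in unbounded domains: global stability and asymptotics toward sound waves

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Maxwellian is globally and asymptotically stable for the hard-sphere Boltzmann equation with isothermal diffuse reflection in every unbounded, uniformly Lipschitz domain of dimension $d=2$ or $3$. Nothing is assumed about the shape of the domain at infinity, and the existence theorem is uniform in the Knudsen number. In the half-space and the half-plane we also determine the large-time profile. A localized perturbation decays in $L^2$ at the optimal rate $t^{-d/4}$, and its leading part is an explicit damped sound wave that depends on the data only through their mass. The main tool is a macroscopic estimate whose constants depend only on the local Lipschitz character of the boundary.

## 1. Introduction

### 1.1. Setting

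A gas at rest, surrounded by walls at its own temperature, should return to rest after a small disturbance, whatever the shape of the walls. For unbounded containers this has been proved only in a few special geometries. Here we prove it in general.

Let $d\in\{2,3\}$. Throughout, $\Omega\subset\mathbb R^d$ is open, connected, unbounded and *uniformly Lipschitz*. This means that there are $r_0\in(0,1]$ and $L_0\ge1$ such that for each $z\in\partial\Omega$, in suitable orthonormal coordinates $(x',x_d)$ centered at $z$,
$$\Omega\cap B(z,r_0)=\{x_d>\Upsilon(x')\}\cap B(z,r_0),\qquad \Upsilon(0)=0,\quad |\nabla\Upsilon|\le L_0 .\tag{1.1}$$
Examples are half-spaces, layers, pipes, cones, exterior domains, rough walls, and non-periodic networks of channels and chambers. Velocities always lie in $\mathbb R^3$. When $d=2$, we set $\partial_{x_3}=0$ and read $x+sv$ as $x+s(v_1,v_2)$.

The Boltzmann equation for hard spheres is
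$$\partial_tF+v\cdot\nabla_xF=Q(F,F),\qquad Q(F,G)=\int_{\mathbb R^3}\!\int_{\mathbb S^2}|(v-u)\cdot\omega|\,[F(u')G(v')-F(u)G(v)]\,d\omega\,du,$$
where $v'=v+[(u-v)\cdot\omega]\omega$ and $u'=u+v-v'$. We write $Q(F,G)=Q^+(F,G)-\nu[F]G$.

Let $\mu=(2\pi)^{-3/2}e^{-|v|^2/2}$, let $n$ be the outer normal, and let $\gamma_\pm=\{(x,v)\in\partial\Omega\times\mathbb R^3:\pm n\cdot v>0\}$. With $F=\mu+\sqrt\mu f$, the problem with diffuse reflection becomes
$$\partial_tf+v\cdot\nabla_xf+\mathcal Lf=\Gamma(f,f),\qquad f|_{\gamma_-}=P_\gamma f,\qquad f(0)=f_0.\tag{1.2}$$
Here
$$\Gamma(f,h)=\frac{Q(\sqrt\mu f,\sqrt\mu h)+Q(\sqrt\mu h,\sqrt\mu f)}{2\sqrt\mu},\qquad \mathcal Lf=-2\Gamma(\sqrt\mu,f),$$
$$P_\gamma f=\sqrt\mu\int f(u)\,\mu^{-1/2}(u)\,d\sigma_x(u),\qquad d\sigma_x=\sqrt{2\pi}\,\mu(u)(n\cdot u)_+\,du .$$

The closest earlier work is the following.

- **Whole space and compact boundaries.** For the whole space see [11, 19]. Guo's $L^2$–$L^\infty$ method [12] treats bounded domains, and Esposito, Guo, Kim and Marra [9] made it uniform in the Knudsen number. Exterior domains were studied by Ukai and Asano [18] and by Jung [14].

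- **Layers.** Chen, Duan and Zhang [6] constructed global solutions in $\mathbb R^2\times(-1,1)$. They also treated the strip $\mathbb R\times(-1,1)$ under an assumption on $\partial_tf(0)$, and left its large-time behavior open. Chen, Duan and Liu [5] analyzed the spectrum in the layer and proved convergence to the heat equation. That paper is our starting point.

- **Half-space.** Chen, Chen and Duan [4] obtained global solutions in $\mathbb R^3_+$ with the decay of the two-dimensional heat equation, which corresponds to $t^{-1/2}$ in $L^2$. They pose two open problems: the optimal rate in $\mathbb R^3_+$, and global well-posedness and stability in the half-plane. Optimal rates for linear models with an absorbing wall are in [2].

- **Fluid models.** Heywood [13] developed the small-data theory of the incompressible Navier–Stokes equations in general domains. Kagei and Kobayashi [15] found the decay of compressible viscous flows in the half-space.

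### 1.2. Main result

Let $\mathbf P$ be the orthogonal projection of $L^2_v$ onto $\ker\mathcal L$, and write
$$\mathbf Pf=\Big(a+b\cdot v+c\,\tfrac{|v|^2-3}2\Big)\sqrt\mu,\qquad \mathbf u[f]=(b,c),\qquad f^\perp=f-\mathbf Pf .$$
Fix $w=e^{\theta|v|^2}$ with $0<\theta<\frac14$, and put $\nu=\nu[\mu]$. We denote by $\|\cdot\|$ and $\|\cdot\|_\infty$ the $L^2$ and $L^\infty$ norms on $\Omega\times\mathbb R^3$, and set $\|f\|_\nu=\|\nu^{1/2}f\|$.

If $f_0\in L^2_\nu$ has square integrable traces and satisfies the boundary condition, we put
$$\dot f_0=-v\cdot\nabla f_0-\mathcal Lf_0+\Gamma(f_0,f_0).$$
Otherwise $\|\dot f_0\|=\infty$. Solutions are defined in Section 2.3.

**Theorem 1.1.** *There are $\delta,\eta,C>0$, depending only on $r_0,L_0,\theta$, with the following property. Suppose that $f_0\in L^2$ satisfies one of the conditions*
$$\|wf_0\|_\infty+\|f_0\|\le\delta,\tag{A}$$
$$d=3\quad\text{and}\quad\|wf_0\|_\infty+\|\mathbf u[f_0]\|_{L^3(\Omega)}+\|f_0\|^{3/4}\|\dot f_0\|^{1/4}\le\delta .\tag{B}$$
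*Then (1.2) has a global solution. It is unique among solutions for which $wf$ is bounded on bounded time intervals, and $F\ge0$ if $F(0)\ge0$. It satisfies*
$$\sup_{t\ge0}\|f(t)\|^2+\int_0^\infty\|f^\perp\|_\nu^2\,dt\le C\|f_0\|^2,\qquad \sup_{t\ge0}\|wf(t)\|_\infty\le C\delta,\tag{1.3}$$
$$\lim_{t\to\infty}\|f(t)\|=0,\qquad \|wf(t)\|_\infty\le Ce^{-\eta t}\|wf_0\|_\infty+C(1+t)^{-1/8}\|f_0\|.\tag{1.4}$$
*Any two such solutions satisfy*
$$\sup_{t\ge0}\|f_1(t)-f_2(t)\|\le C\|f_1(0)-f_2(0)\|.\tag{1.5}$$

**Remark 1.1.** Condition (A) involves no derivatives and no $L^q$ norm with $q<2$. The theorem settles the half-plane problem of [4] and gives convergence to equilibrium in the strip of [6]. In the layer, it gives global existence in the borderline case $q=2$ of [5] without the condition imposed there on the averaged density. We do not claim that the exponent $1/8$ is optimal.

**Remark 1.2.** Let $0<\epsilon\le1$, and let $F=\mu+\epsilon\sqrt\mu g$ solve $\epsilon\partial_tF+v\cdot\nabla F=\epsilon^{-1}Q(F,F)$ in $\Omega$. Then $f=\epsilon g(\epsilon^2t,\epsilon x,v)$ solves (1.2) in $\epsilon^{-1}\Omega$, which satisfies (1.1) with the same constants. Condition (A) for $d=2$ and condition (B) become, respectively,
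$$\epsilon\|wg_0\|_\infty+\|g_0\|\le\delta,\qquad \epsilon\|wg_0\|_\infty+\|\mathbf u[g_0]\|_{L^3}+\|g_0\|^{3/4}\|\partial_tg(0)\|^{1/4}\le\delta .$$
Thus the global bounds are uniform in the Knudsen number $\epsilon$.

For the second theorem put $c_s=\sqrt{5/3}$, $\psi=\frac13|v|^2\sqrt\mu$, and, for a unit vector $\omega$,
$$e_\pm(\omega)=\psi\pm c_s(v\cdot\omega)\sqrt\mu,\qquad q_\pm=(v\cdot\omega\mp c_s)e_\pm,\qquad \kappa=\tfrac3{10}\langle\mathcal L^{-1}q_\pm,q_\pm\rangle_{L^2_v} .$$
One checks that $\mathbf Pq_\pm=0$. By isotropy, $\kappa>0$ depends neither on $\omega$ nor on the sign. Define the damped sound wave $W$ by its Fourier transform on $\mathbb R^d$:
$$\widehat W(t,\xi)=e^{-\kappa|\xi|^2t}\sum_\pm e^{\mp ic_s|\xi|t}e_\pm(\xi/|\xi|),\qquad\text{where }\ \hat g(\xi)=\int e^{-ix\cdot\xi}g\,dx.\tag{1.6}$$

**Theorem 1.2.** *Let $\Omega=\mathbb R^d_+=\{x_d>0\}$ with $d=2$ or $3$. Suppose that $\delta_*=\|\langle x\rangle^4wf_0\|_\infty$ is sufficiently small, and let $M=\iint f_0\sqrt\mu\,dv\,dx$. Then*
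$$\|f(t)\|\le C\delta_*(1+t)^{-d/4},\qquad \lim_{t\to\infty}t^{d/4}\|f(t)-MW(t)\|=0 .$$
*In particular,*
$$\lim_{t\to\infty}t^{d/4}\|f(t)\|=\sqrt{10/3}\,(8\pi\kappa)^{-d/4}|M|.$$

**Remark 1.3.** This answers the question on the optimal rate in [4, Remark 1]. It is the half-space counterpart of [5, Theorem 1.2]. In both geometries the wall absorbs momentum and heat, and only the mass determines the profile. In the layer the mass diffuses, whereas in the half-space it is radiated as sound.

### 1.3. Difficulty and key ideas

- *No Fourier transform and no Poincaré inequality.* On each small space-time cylinder we approximate $f$ by a polynomial solution of the macroscopic equations of [11]. Next to a wall, this polynomial can be taken to be a constant density. Gluing gives a smooth fluid field whose velocity and temperature vanish near $\partial\Omega$. After extension by zero, the Korn and Sobolev inequalities of $\mathbb R^d$ apply. Local space-time inequalities of related type appear in [1, 7], and our control of the density gradient follows Kawashima [16].

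- *No decay to control the nonlinearity.* The density does not interact with itself, a fact also used in [14]. Hence $\Gamma(f,f)$ is controlled by the dissipation alone. The same structure gives (1.5). Applied to $f(t+1)$ and $f(t)$, that estimate replaces the time-derivative estimates of [6, 9, 14] and produces a decay rate.

- *Sound waves at a wall.* For large $t$, a solution of the linear problem in $\mathbb R^d_+$ is close to a pure density near the wall. This density equals the normal momentum flux, whose gradient is small. By duality, localized data can be replaced by a wide pressure pulse of the same mass. Such a pulse reflects with negligible loss.

### 1.4. Outline

Section 2 contains preliminaries, and Section 3 the macroscopic estimate. Section 4 treats the linear semigroup. Both theorems are proved in Section 5. The appendix constructs linear solutions and their traces.

### 1.5. Other notations

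We write $\langle\cdot,\cdot\rangle$ and $(\cdot,\cdot)$ for the $L^2$ pairings in $v$ and in $(x,v)$. Single bars denote norms in $v$, and $\|g\|_*=\|\nu^{-1/2}g\|$. The norm $|\cdot|_{\gamma_+}$ is that of $L^2(\gamma_+,|n\cdot v|\,dS\,dv)$. The backward exit time is $t_{\mathbf b}(x,v)\in(0,\infty]$, and $x_{\mathbf b}=x-t_{\mathbf b}v$. Constants in $\lesssim$ depend only on $r_0,L_0,\theta$ unless stated otherwise.

## 2. Preliminary

### 2.1. Properties of $K$ and $\Gamma$

**Lemma 2.1** ([10, 12]). *We have $\mathcal L=\nu-K$, where $\nu\sim1+|v|$ and $K$ is bounded and symmetric on $L^2_v$. The operator $\mathcal L$ commutes with orthogonal transformations of $v$, and $\langle\mathcal Lf,f\rangle\ge\sigma_0|f^\perp|_\nu^2$ for some $\sigma_0>0$. If $\mathbf k$ is the kernel of $K$, then $\mathbf k_w(v,u)=|\mathbf k(v,u)|w(v)/w(u)$ satisfies*
$$\mathbf k_w\lesssim|v-u|^{-1}e^{-|v-u|^2/C},\qquad \int\mathbf k_w\,du\lesssim(1+|v|)^{-1}.$$
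*Moreover $\mathbf P\Gamma=0$, and*
$$|\nu^{-1}w\Gamma(f,h)|_\infty\lesssim|wf|_\infty|wh|_\infty,\qquad|\Gamma(f,h)|_*\lesssim|f|_\nu|h|_\nu.\tag{2.1}$$

The last bound follows from Cauchy–Schwarz and the pre-post collisional change of variables. Note that $|f|_\nu\lesssim|wf|_\infty$. The kernel bounds show that for each $\varepsilon>0$ there is $R$ with
$$\mathbf k_w\le R\,\mathbf 1_{|u|\le R}+\mathbf k',\qquad\sup_v\int\mathbf k'\,du\le\varepsilon.\tag{2.2}$$

### 2.2. Local geometry

Let $\varrho=r_0/(400L_0)$ and $s_0=\frac14+\varrho/r_0$. For $z\in\partial\Omega$, in the coordinates of (1.1), let $\mathbf e_d$ be the $d$-th basis vector and put
$$B_z=B(\tfrac{r_0}2\mathbf e_d,10\varrho)\subset\Omega,\qquad V_z=\{v\in\mathbb R^3:|v-2r_0\mathbf e_d|<\varrho\}.$$
If $x\in\overline\Omega\cap B(z,\varrho)$ and $y\in B_z$, then $(y-x)_d>L_0|(y-x)'|$. Hence the segment $(x,y]$ lies in $\Omega$. For such $x$ and for $v\in V_z$,
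$$x+sv\in B_z\quad\text{for }\tfrac14\le s\le s_0,\qquad\text{and}\qquad -n(x)\cdot v\ge r_0/L_0\quad\text{if }x\in\partial\Omega.\tag{2.3}$$
In particular, for a.e. $x\in\partial\Omega$ we have $\sigma_x(-V_x)\gtrsim1$ and $t_{\mathbf b}(x,\cdot)\ge\frac14$ on $-V_x$. Therefore
$$\int e^{-\nu(u)t_{\mathbf b}(x,u)/2}\,d\sigma_x(u)\le q_0<1.\tag{2.4}$$

Let $\ell=\varrho/20$, let $\{z_j\}$ be a maximal $\ell$-separated subset of $\Omega$, and set $\Omega_j=\Omega\cap B(z_j,6\ell)$. Call $j$ a *wall index* if $|z_j-z|<6\ell$ for some $z\in\partial\Omega$. In that case fix such a $z$ and put $B_j=B_z$; note that $\Omega_j\subset B(z,\varrho)$. For the other indices put $B_j=\Omega_j$, which is a ball.

Call $i$ and $j$ *neighbors* if $|z_i-z_j|<4\ell$. Then $\Omega_i\cap\Omega_j\supset\Omega\cap B(z_i,2\ell)$, and by (2.3) this set contains a ball of radius $\gtrsim1$. The balls $B(z_j,2)$ have bounded overlap.

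**Lemma 2.2.** *For $\varphi\in H^1(\Omega)$,*
$$\sup_y\|\varphi\|^2_{L^2(\Omega\cap B(y,1))}\lesssim\|\varphi\|_{L^2}\|\nabla\varphi\|_{L^2}.$$

*Proof.* Let $\bar\varphi_j$ be the mean of $\varphi^2$ over $B_j$, and let $p_j=\|\nabla(\varphi^2)\|_{L^1(\Omega\cap B(z_j,2))}$. Every point of $\Omega_j$ is joined to every point of $B_j$ by a segment in $\Omega$. The usual proof of Poincaré's inequality therefore gives $\|\varphi^2-\bar\varphi_j\|_{L^1(\Omega_j)}\lesssim p_j$. Hence $|\bar\varphi_i-\bar\varphi_j|\lesssim p_i+p_j$ for neighbors.

Since $\Omega$ is connected and unbounded, each index starts an infinite chain of distinct neighbors. Along this chain $\bar\varphi_j\to0$. Summing, we obtain $\bar\varphi_j+p_j\lesssim\|\nabla(\varphi^2)\|_{L^1(\Omega)}$ for every $j$. ∎

### 2.3. The linear problem

Let $J=[s,T]$ and $g\in L^2(J;L^2_*)$. A *solution* of
$$\partial_tf+v\cdot\nabla f+\mathcal Lf=g,\qquad f|_{\gamma_-}=P_\gamma f\tag{2.5}$$
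is a function $f\in C(J;L^2)\cap L^2(J;L^2_\nu)$ that solves the equation along almost every characteristic and whose traces lie in $L^2(J\times\gamma_\pm)$ and satisfy the boundary condition. A solution of (1.2) is a solution of (2.5) with $g=\Gamma(f,f)$.

**Lemma 2.3.** *For each $f(s)\in L^2$, problem (2.5) has a unique solution, and*
$$\|f(T)\|^2+\int_J\big(2(\mathcal Lf,f)+|(I-P_\gamma)f|^2_{\gamma_+}\big)\,dt=\|f(s)\|^2+2\int_J(g,f)\,dt.\tag{2.6}$$
*If $wf(s)$ and $\nu^{-1}wg$ are bounded, then $wf$ and its traces are bounded by $C_{|J|}(\|wf(s)\|_\infty+\|\nu^{-1}wg\|_{L^\infty})$.*

The proof is in the appendix. For a solution of (2.5), define
$$E_J=\sup_J\|f\|,\qquad D_J^2=\int_J\big(\|f^\perp\|_\nu^2+\|g\|_*^2\big)\,dt,\qquad\Lambda_J=\sup_y\|f\|_{L^2(J\times(\Omega\cap B(y,1))\times\mathbb R^3)}.$$
By (2.6),
$$E_J+D_J\lesssim\|f(s)\|+\|g\|_{L^2(J;L^2_*)}\qquad\text{if }|J|\le2\text{ or }\mathbf Pg=0.\tag{2.7}$$

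## 3. Macroscopic estimate

For $m=(\alpha,\beta,\zeta)$ with values in $\mathbb R\times\mathbb R^3\times\mathbb R$, put
$$\Phi m=(\alpha+\beta\cdot v+\zeta|v|^2)\sqrt\mu,\qquad\mathcal Am=\big(\partial_t\alpha,\ \ \partial_t\beta+\nabla\alpha,\ \ \partial_t\zeta\,\mathrm{Id}+\operatorname{sym}\nabla\beta,\ \ \nabla\zeta\big).$$
The entries of $\mathcal Am$ are the coefficients of $(\partial_t+v\cdot\nabla)\Phi m$ with respect to the linearly independent functions $\{1,v_i,v_iv_j,|v|^2v_i\}\sqrt\mu$.

**Proposition 3.1.** *Let $f$ solve (2.5) on an interval $J$ of integer length. There is a smooth field $m$ on $J\times\Omega$, with $\beta=0$ and $\zeta=0$ near $\partial\Omega$, such that*
$$\|f-\Phi m\|_{L^2(J;L^2_\nu)}\lesssim D_J,\qquad\sup_J\|m\|_{H^1}\lesssim E_J,\qquad\|m\|_{L^\infty}\lesssim\Lambda_J,\tag{3.1}$$
$$\big\|\big(\nabla\beta,\ \nabla\zeta,\ \partial_t\alpha,\ \partial_t\zeta,\ \partial_t\beta+\nabla\alpha\big)\big\|_{(L^2\cap L^\infty)(J;L^2)}\lesssim D_J,\tag{3.2}$$
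$$\|\nabla_{t,x}m\|_{L^2(J\times\Omega)}\lesssim E_J+D_J.\tag{3.3}$$

*Proof.* Put $G=g-\mathcal Lf$. For a unit interval $I\subset J$, let $\mathfrak d=\mathfrak d_{I,j}$ be defined by
$$\mathfrak d^2=\int_I\int_{\Omega\cap B(z_j,2)}\big(|f^\perp|_\nu^2+|g|_*^2\big)\,dx\,dt .$$
Note that $|G|_*\lesssim|f^\perp|_\nu+|g|_*$.

*Step 1: approximation on $B_j$.* Every third derivative of $m$ is a linear combination of second derivatives of $\mathcal Am$. To see this, write $\equiv$ for equality modulo derivatives of $\mathcal Am$ of the matching order. From $\partial_t\alpha\equiv0$ we get $\partial_t^2\beta\equiv0$. From $\nabla\zeta\equiv0$ we get $\nabla\operatorname{sym}\nabla\beta\equiv0$, and so $\nabla^2\beta\equiv0$. Finally,
$$\partial_t^3\zeta\equiv-\partial_t^2\partial_1\beta_1\equiv0,\qquad\nabla^3\alpha\equiv-\partial_t\nabla^2\beta\equiv0 .$$
Thus $\mathcal N=\ker\mathcal A$ consists of polynomials of degree at most two.

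Nečas's inequality [17] states that $\|m\|_{L^2}\lesssim\|m\|_{H^{-3}}+\|\nabla^3_{t,x}m\|_{H^{-3}}$ on a bounded Lipschitz domain. We use it on $I\times B_j$, which has one of two fixed shapes. Since $L^2$ embeds compactly in $H^{-3}$, the standard contradiction argument gives
$$\operatorname{dist}_{L^2(I\times B_j)}(m,\mathcal N)\lesssim\|\mathcal Am\|_{H^{-1}(I\times B_j)}.$$
Write $\mathbf Pf=\Phi m_f$. Then $(\partial_t+v\cdot\nabla)\Phi m_f=G-(\partial_t+v\cdot\nabla)f^\perp$. Taking velocity moments gives $\|\mathcal Am_f\|_{H^{-1}(I\times B_j)}\lesssim\mathfrak d$. Hence there is $p\in\mathcal N$ such that $r=f-\Phi p$ satisfies
$$\|r\|_{L^2(I\times B_j\times\mathbb R^3)}\lesssim\mathfrak d,\qquad(\partial_t+v\cdot\nabla)r=G .$$

*Step 2: wall indices.* Let $z$ be the boundary point attached to $j$, let $\Sigma=\partial\Omega\cap B(z,\varrho)$, and let $I'$ be the first half of $I$. For $t\in I'$, $x\in\Omega_j\cup\Sigma$, $v\in V_z$ and $s\in[\frac14,s_0]$,
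$$r(t,x,v)=r(t+s,x+sv,v)-\int_0^sG(t+s',x+s'v,v)\,ds'.$$
By (2.3), $x+sv\in B_j$. The map $(x,s)\mapsto x+sv$ is injective on $\Sigma\times(0,s_0)$, with Jacobian $|n\cdot v|\gtrsim1$. Squaring and integrating in all variables, we find
$$\|r\|_{L^2(I'\times\Omega_j\times V_z)}+\|r\|_{L^2(I'\times\Sigma\times V_z)}\lesssim\mathfrak d .$$
On the second half of $I$, the bound over $\Omega_j$ holds with $-V_z$ in place of $V_z$, by using backward characteristics. The $L^2(\pm V_z)$ norms are norms on $\ker\mathcal L$, and $r^\perp=f^\perp$. Therefore $\|r\|_{L^2(I\times\Omega_j\times\mathbb R^3)}\lesssim\mathfrak d$.

On $\Sigma\times V_z\subset\gamma_-$, the function $f$ is a multiple of $\sqrt\mu$. So the bound over $\Sigma$ gives $\|(\beta_p,\zeta_p)\|_{L^2(I'\times\Sigma)}\lesssim\mathfrak d$. We claim that, in coordinates centered at $I\times\{z\}$,
$$\operatorname{dist}\big(p,\mathbb R(1,0,0)\big)\lesssim\|(\beta_p,\zeta_p)\|_{L^2(I'\times\Sigma)}\qquad\text{for all }p\in\mathcal N.$$
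Otherwise, the Arzelà–Ascoli theorem gives a Lipschitz graph $\Sigma_\infty$ over $\{|x'|<\varrho/(2L_0)\}$ and an element $p\in\mathcal N\setminus\mathbb R(1,0,0)$ with $(\beta_p,\zeta_p)=0$ on $I'\times\Sigma_\infty$. Since $\nabla\zeta_p=0$, we have $\zeta_p=0$. Then $\beta_p(t,\cdot)$ is an infinitesimal rigid motion of $\mathbb R^3$. It vanishes on $\Sigma_\infty$ (on $\Sigma_\infty\times\mathbb R$ if $d=2$), which is not contained in a line. Thus $\beta_p=0$, and then $\alpha_p$ is constant. This contradiction proves the claim.

Now let $\Phi p_{I,j}$ be the orthogonal projection of $f$ in $L^2(I\times\Omega_j\times\mathbb R^3)$ onto $\mathbb R\sqrt\mu$ for wall indices, and onto $\Phi\mathcal N$ otherwise. We have proved, with norms over $I\times\Omega_j\times\mathbb R^3$, that
$$\|f-\Phi p_{I,j}\|_{L^2}\lesssim\mathfrak d_{I,j},\qquad\|\Phi p_{I,j}\|_{L^2}\le\|f\|_{L^2}.\tag{3.4}$$

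*Step 3: gluing.* Cover $J$ by unit intervals $I\subset J$ spaced by $\frac12$. Take smooth partitions of unity $\{\chi_I(t)\}$ on $J$ and $\{\chi_j(x)\}$ on $\Omega$, subordinate to these intervals and to the balls $B(z_j,2\ell)$, with uniformly bounded derivatives. Define
$$m=\sum_{I,j}\chi_I\chi_j\,p_{I,j}.$$
Only wall indices contribute within distance $4\ell$ of $\partial\Omega$, so $\beta$ and $\zeta$ vanish there.

If $(I,j)$ and $(\tilde I,i)$ are neighbors in time and space, their cylinders share a cylinder of size $\gtrsim1$. By (3.4) and the equivalence of norms on polynomials,
$$|p_{I,j}-p_{\tilde I,i}|\lesssim\mathfrak d_{I,j}+\mathfrak d_{\tilde I,i}\quad\text{on }I\times\Omega_j .$$
Since $\mathcal Ap_{\tilde I,i}=0$ and the cutoffs sum to one, it follows that
$$|m-p_{I,j}|+|\mathcal Am|\lesssim\sum_{\text{neighbors}}\mathfrak d_{\tilde I,i}\quad\text{on the support of }\chi_I\chi_j .$$
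Summing with bounded overlap gives $\|\mathcal Am\|_{(L^2\cap L^\infty)(J;L^2)}\lesssim D_J$ and the first bound in (3.1). The other two bounds follow from the second inequality in (3.4).

*Step 4: global estimates.* Extend $\beta$ by zero to $\mathbb R^d$. Integration by parts gives
$$\big\|\operatorname{sym}\nabla\beta-\tfrac13(\operatorname{div}\beta)\mathrm{Id}\big\|_{L^2}^2=\tfrac12\|\nabla\beta\|_{L^2}^2+\tfrac16\|\operatorname{div}\beta\|_{L^2}^2 .$$
The matrix on the left is the trace-free part of the third entry of $\mathcal Am$. This controls $\nabla\beta$, then $\partial_t\zeta$, and proves (3.2). Finally,
$$\|\partial_t\beta\|_{L^2}^2+\|\nabla\alpha\|_{L^2}^2=\|\partial_t\beta+\nabla\alpha\|_{L^2}^2-2\frac d{dt}\int_\Omega\beta\cdot\nabla\alpha-2\int_\Omega\partial_t\alpha\operatorname{div}\beta .$$
Integrating over $J$ gives (3.3). ∎

**Corollary 3.2.** *Let $f$ solve (2.5) on $J=[s,T]$, of integer length.*

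*(a) For $0\le\tau\le1$, and for the partition of $J$ into unit intervals $I$,*
$$\int_s^{T-\tau}\|f(t+\tau)-f(t)\|^2dt\lesssim E_J^2+D_J^2,\qquad\sum_I\Lambda_I^4\lesssim E_J^4+D_J^4 .$$

*(b) If $T=s+2$ and $\Delta=\sup_{s\le t\le s+1}\|f(t+1)-f(t)\|$, then $\Lambda_J^2\lesssim E_J(D_J+\Delta)$. If $\Omega=\mathbb R^d_+$, this also holds with the balls in the definition of $\Lambda_J$ replaced by slabs $\{|x_d-y_d|<1\}$.*

*Proof.* The first bound in (a) follows from (3.1) and (3.3). By Lemma 2.2,
$$\Lambda_I^2\lesssim\|f-\Phi m\|^2_{L^2(I;L^2)}+E_J\|\nabla m\|_{L^2(I\times\Omega)} .$$
Squaring and summing gives the second bound.

For (b), put $\bar\alpha(t)=\int_t^{t+1}\alpha$. Then
$$\nabla\bar\alpha(t)=\beta(t)-\beta(t+1)+\int_t^{t+1}(\partial_t\beta+\nabla\alpha).$$
By (3.1) and (3.2), some $t_*\in[s,s+1]$ satisfies $\|\nabla\bar\alpha(t_*)\|_{L^2}\lesssim\Delta+D_J$. Let $\bar m=(\bar\alpha(t_*),\beta,\zeta)$. Since $\partial_t\alpha$ is controlled by $D_J$,
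$$\|f-\Phi\bar m\|_{L^2(J;L^2)}\lesssim\min(D_J,E_J),\qquad\sup_J\|\bar m\|_{L^2}\lesssim E_J,\qquad\sup_J\|\nabla\bar m\|_{L^2}\lesssim\Delta+D_J .$$
Apply Lemma 2.2 to $\bar m$. For slabs, use instead $\sup_{x_d}\|\bar m\|^2_{L^2_{x'}}\le2\|\bar m\|_{L^2}\|\partial_d\bar m\|_{L^2}$. ∎

## 4. Linear estimate

Let $S(t)$ be the contraction semigroup on $L^2$ defined by (2.5) with $g=0$. In this section $\|\cdot\|$ also denotes the operator norm.

### 4.1. General domains

**Proposition 4.1.** *For $0\le\tau\le1$,*
$$\|S(t+\tau)-S(t)\|\lesssim(1+t)^{-1/2}.\tag{4.1}$$
*Moreover, $S(t)h\to0$ in $L^2$ for every $h\in L^2$.*

*Proof.* The function $t\mapsto\|S(t)(S(\tau)-I)h\|^2$ is nonincreasing. By (2.7) and Corollary 3.2(a), its integral is $\lesssim\|h\|^2$. This proves (4.1), and shows that $S(t)\to0$ strongly on the range of $I-S(1)$.

Since $S(1)$ is a contraction, the orthogonal complement of this range is $\{h:S(1)h=h\}$. For such $h$, the solution is 1-periodic, and (2.6) gives $D_J=0$. Corollary 3.2(b) then gives $h=0$. So the range is dense. ∎

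We also need a duality formula. Let $\mathcal Rf(v)=f(-v)$. Suppose that $\Psi$ solves the equation in (2.5), with square integrable traces but not necessarily with the boundary condition. Green's formula gives
$$(\Psi(t),\mathcal Rh)-(\Psi(0),\mathcal RS(t)h)=\int_0^t\Big[(g(s),\mathcal RS(t-s)h)-\int_{\partial\Omega\times\mathbb R^3}(n\cdot v)\,\Psi(s)\,\mathcal RS(t-s)h\Big]ds.\tag{4.2}$$
If $\Psi$ satisfies the boundary condition, the contributions of $\gamma_+$ and $\gamma_-$ cancel. Hence $S(t)^*=\mathcal RS(t)\mathcal R$.

### 4.2. The half-space: behavior near the wall

For the rest of this section, $\Omega=\mathbb R^d_+$. Let $k$ be the Fourier variable of $x'$, and let $\nabla'=\nabla_{x'}$. The multipliers
$$\mathsf N=\min(1,|k|),\qquad\mathsf M_t=(1+t\mathsf N^2)^{-1}$$
commute with $S$.

For $f=S(t)h$ and horizontal $y$ with $|y|\le1$, (3.1) and (3.3) give $\int_0^\infty\|f(t,\cdot+y)-f(t)\|^2dt\lesssim\|h\|^2$. Averaging over $y$ yields $\int_0^\infty\|\mathsf NS(t)h\|^2dt\lesssim\|h\|^2$, and the integrand is nonincreasing. Therefore
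$$\|\mathsf NS(t)\|\lesssim t^{-1/2},\qquad\|\mathsf M_t^{-1}S(t/2)\|\le1+t\|\mathsf NS(t/4)\|^2\lesssim1.\tag{4.3}$$

Fix $0\le\chi_0\in C_c^\infty(0,1)$ with integral one, and define
$$\bar S(t)=\int\chi_0(s)\,S(t+s)\,\mathbf 1_{|k|\le1}\,ds .$$
For $\|h\|\le1$ and $t\ge1$, the function $U=\bar S(t)h$ is a stationary solution of (2.5) with source $g=\int\chi_0'(s)S(t+s)\mathbf 1_{|k|\le1}h\,ds$. By (4.1), (4.3) and (2.7),
$$\|S(t)-\bar S(t)\|+\|g\|+\|\nabla'U\|_\nu\lesssim t^{-1/2}.\tag{4.4}$$

**Lemma 4.2.** *Let $\Pi=\langle U,v_d^2\sqrt\mu\rangle$, $\pi_0=\Pi|_{x_d=0}$ and $H=U-\pi_0\sqrt\mu$. Then*
$$\|U^\perp\|_\nu+\|\pi_0\|_{L^2}+\|\langle x_d\rangle^{-1}H\|_\nu\lesssim t^{-1/4},\qquad\|x_d^{-1}(\Pi-\pi_0)\|_{L^2}\lesssim t^{-1/2}.\tag{4.5}$$
*Furthermore, as $t\to\infty$, uniformly for $\|h\|\le1$,*
$$|(I-P_\gamma)U|_{\gamma_+}+\|\langle x_d\rangle^{-2}H\|=o(t^{-1/4}).\tag{4.6}$$

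*Proof.* By (2.6), $\|U^\perp\|_\nu^2\lesssim\|g\|\|U\|\lesssim t^{-1/2}$. Let $b_d=\langle U,v_d\sqrt\mu\rangle$, which vanishes on the wall. Testing the equation with $\sqrt\mu$ and $v_d\sqrt\mu$, and using (4.4), we get $\|\partial_d(b_d,\Pi)\|_{L^2}\lesssim t^{-1/2}$. Hardy's inequality, the trace inequality and the restriction $|k|\le1$ then give
$$\|x_d^{-1}(b_d,\Pi-\pi_0)\|_{L^2}\lesssim t^{-1/2},\qquad\|\pi_0\|_{L^2}\lesssim t^{-1/4},\qquad\|\nabla'\pi_0\|_{L^2}\lesssim t^{-1/2}.\tag{4.7}$$

Let $G$ be any stationary solution of (2.5), with source $g_1$. The map $G\mapsto G-\langle G,v_d^2\sqrt\mu\rangle\sqrt\mu$ annihilates multiples of $\sqrt\mu$. So Proposition 3.1 and Hardy's inequality for $(\beta,\zeta)$ give
$$\big\|\langle x_d\rangle^{-1}\big(G-\langle G,v_d^2\sqrt\mu\rangle\sqrt\mu\big)\big\|_\nu\lesssim\|G^\perp\|_\nu+\|g_1\|_*.\tag{4.8}$$
Taking $G=U$ completes the proof of (4.5).

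Given $\varepsilon,R>0$, choose a compactly supported function $\chi(x_d)\in[0,1]$ with $\chi=1$ on $[0,R]$ and $|\chi'|\le\varepsilon\langle x_d\rangle^{-1}$. This is possible because $\langle x_d\rangle^{-1}$ is not integrable. Then $G=\chi H$ is a stationary solution with source
$$g_1=\chi'v_dH+g_2,\qquad g_2=\chi\big(g-v'\cdot\nabla'\pi_0\sqrt\mu\big),$$
where $v'$ now denotes the tangential velocity. By (4.5) and (4.7),
$$\|\chi'H\|_\nu\lesssim\varepsilon t^{-1/4},\qquad\|g_2\|\le C_\chi t^{-1/2},\qquad\|G\|\le C_\chi t^{-1/4}.$$
By parity, the quadratic form $\langle v_d\mathbf PH,\mathbf PH\rangle$ vanishes when $b_d=0$. Hence $|\langle v_dH,H\rangle|\lesssim|H|_\nu(|H^\perp|_\nu+|b_d|)$. The energy identity for $G$ now gives
$$\|G^\perp\|_\nu^2+|(I-P_\gamma)U|_{\gamma_+}^2\lesssim\varepsilon t^{-1/4}\big(\|G^\perp\|_\nu+C_\chi t^{-1/2}\big)+C_\chi t^{-3/4}.$$
Combining this with (4.7) and (4.8), we obtain
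$$|(I-P_\gamma)U|_{\gamma_+}+\|\langle x_d\rangle^{-1}\chi H\|\lesssim\varepsilon t^{-1/4}+C_\chi t^{-3/8}.$$
By (4.5), the region $x_d>R$ contributes $O(R^{-1}t^{-1/4})$ to $\|\langle x_d\rangle^{-2}H\|$. Since $\varepsilon$ and $R$ are arbitrary, (4.6) follows. ∎

### 4.3. Reflection of a wide pulse

**Lemma 4.3.** *Let $\varphi\in L^2(\mathbb R^d)$ be even in $x_d$, and let $\varphi_t=t^{-d/4}\varphi(\cdot/\sqrt t)$. Then*
$$\lim_{t\to\infty}\big\|S(t)(2\varphi_t\psi)-\varphi_t*W(t)\big\|=0 .$$

*Proof.* Both terms are $O(\|\varphi\|_{L^2})$ uniformly in $t$. We may therefore assume $\hat\varphi\in C_c^\infty(\{\xi_d\ne0\})$, and we let constants depend on $\varphi$.

We first construct approximate acoustic modes, as in [8]. Put $\omega=\xi/|\xi|$ and $\lambda_\pm=\mp ic_s|\xi|-\kappa|\xi|^2$. We seek $\tilde e_\pm=e_\pm+|\xi|e^1_\pm+|\xi|^2e^2_\pm$ with
$$\mathcal Le^1_\pm=-iq_\pm,\qquad\mathcal Le^2_\pm=\kappa e_\pm-i(v\cdot\omega\mp c_s)e^1_\pm .$$
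Take $e^1_\pm=-i\mathcal L^{-1}q_\pm+n_\pm$ with $n_\pm\in\ker\mathcal L$ orthogonal to $e_\pm$. On $\ker\mathcal L$, the symmetric operator $\mathbf P(v\cdot\omega)$ has eigenvalues $0$ and $\pm c_s$. The latter are simple, with eigenvectors $e_\pm$, and $|e_\pm|^2=10/3$. By the definition of $\kappa$, there is thus a unique $n_\pm$ for which the second equation is solvable. We choose $e^2_\pm\perp\ker\mathcal L$.

The functions $\nu e^1_\pm$ and $\nu e^2_\pm$ belong to $L^2_v$. They depend smoothly on $\omega$ and are equivariant under reflections. For bounded $\xi$,
$$|(\lambda_\pm+iv\cdot\xi+\mathcal L)\tilde e_\pm|\lesssim|\xi|^3 .$$

For $0\le s\le t$, define $\widehat\Psi(s)=\hat\varphi_t\sum_\pm e^{\lambda_\pm s}\tilde e_\pm$. Since $|\xi|\sim t^{-1/2}$ on the support of $\hat\varphi_t$, we have in $L^2$
$$(\partial_s+v\cdot\nabla+\mathcal L)\Psi=O(t^{-3/2}),\qquad\Psi(0)=2\varphi_t\psi+O(t^{-1/2}),\qquad\Psi(t)=\varphi_t*W(t)+O(t^{-1/2}).$$
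By (4.2), it remains to show that the boundary term there tends to zero uniformly for $\|h\|\le1$.

The function $\Psi$ is invariant under $(x_d,v_d)\mapsto(-x_d,-v_d)$. So $\langle\Psi,v_d\sqrt\mu\rangle=0$ on the wall, and $P_\gamma S(t-s)h$ does not contribute. The boundary term is therefore at most
$$\int_0^t|\Psi(s)|_{L^2(\gamma_+\cup\gamma_-)}\,|(I-P_\gamma)S(t-s)h|_{\gamma_+}\,ds.\tag{4.9}$$
The tangential Fourier transform of the trace of $\Psi$ is $(2\pi)^{-1}\int\widehat\Psi\,d\xi_d$. Rescale $\xi$ by $\sqrt t$. Since $\partial_{\xi_d}|\xi|\ne0$ on the support of $\hat\varphi$, two integrations by parts in $\xi_d$ give
$$|\Psi(s)|_{L^2(\gamma_+\cup\gamma_-)}\lesssim t^{-1/4}(1+s/\sqrt t)^{-2}.$$
On the other hand, (4.6), together with (2.6) and (4.4) applied to the solution $(S-\bar S)(s)h$, gives
$$\int_\tau^{\tau+1}|(I-P_\gamma)S(s)h|^2_{\gamma_+}\,ds=o(\tau^{-1/2})\quad\text{uniformly in }h.$$
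So the range $s\le t/2$ contributes $t^{-1/4}\cdot t^{1/2}\cdot o(t^{-1/4})=o(1)$ to (4.9). By (2.6), the range $s\ge t/2$ contributes $O(t^{-3/4})$. ∎

### 4.4. Asymptotic behavior of $S(t)$ in the half-space

Put $\|g\|_Z=\|g\|_{L^2_{x_d,v}L^1_{x'}}+\|g\|$.

**Proposition 4.4.** *(a) If $\langle x_d\rangle g\in Z$ and $M=\iint g\sqrt\mu\,dv\,dx$, then*
$$\|S(t)g\|\lesssim(1+t)^{-d/4}\|\langle x_d\rangle g\|_Z,\qquad\|S(t)g-MW(t)\|=o(t^{-d/4}).$$

*(b) If $g\in Z$ and $\mathbf Pg=0$, then $\|S(t)g\|\lesssim(1+t)^{-d/4}\|g\|_Z$ and $\|S(t)g\|=o(t^{-d/4})$.*

*Proof.* Let $t\ge2$ and $\|h\|\le1$. Plancherel's theorem gives $\|\mathsf M_tg\|\lesssim t^{-(d-1)/4}\|g\|_Z$. By (4.3), Lemma 4.2 applies, up to a constant factor, to
$$U=\bar S(t/2)\,\mathsf M_t^{-1}S(t/2)h .$$
By duality and (4.4),
$$(S(t)g,\mathcal Rh)=(\mathsf M_t\mathcal Rg,U)+O\big(t^{-(d+1)/4}\|g\|_Z\big).\tag{4.10}$$
If $\mathbf Pg=0$, only $U^\perp$ contributes, and (4.5) gives the bound in (b).

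In general, let $\mathfrak m(x')=\iint g\sqrt\mu\,dv\,dx_d$, so that $\|\mathfrak m\|_{L^1\cap L^2}\lesssim\|\langle x_d\rangle g\|_Z$. Then
$$(\mathsf M_t\mathcal Rg,U)=\int\pi_0\,\mathsf M_t\mathfrak m\,dx'+(\mathsf M_t\mathcal Rg,H),$$
and (4.5) gives the bound in (a).

In view of these two bounds, it suffices to prove the limit in (a) when $g$ has bounded support in $x_d$. The limit in (b) is then the case $M=0$. For such $g$, (4.6) gives
$$(S(t)g,\mathcal Rh)=\int\pi_0\,\mathsf M_t\mathfrak m\,dx'+o(t^{-d/4}).\tag{4.11}$$

Let $\mathcal G_s$ and $\mathcal G'_s$ be the heat kernels of $\mathbb R^d$ and $\mathbb R^{d-1}$. Fix $\varepsilon\in(0,1)$ and put $g_\varepsilon=2M\mathcal G_{\varepsilon t}\psi$. Since $\psi=\mathbf P(v_d^2\sqrt\mu)$,
$$\langle U,\psi\rangle=\pi_0+(\Pi-\pi_0)+O(|U^\perp|).$$
We also have
$$\|g_\varepsilon\|_Z\le C_\varepsilon|M|t^{-1/4},\qquad\|\mathcal G_{\varepsilon t}\|_{L^2}\le C_\varepsilon t^{-d/4},\qquad\|x_d\mathsf M_t\mathcal G_{\varepsilon t}\|_{L^2}\lesssim t^{-(d-1)/4}(\varepsilon t)^{1/4}.$$
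Hence (4.10) and (4.5) give
$$(S(t)g_\varepsilon,\mathcal Rh)=M\int\pi_0\,\mathsf M_t\mathcal G'_{\varepsilon t}\,dx'+O\big(|M|\varepsilon^{1/4}t^{-d/4}\big)+o(t^{-d/4}).\tag{4.12}$$
The function $\hat{\mathfrak m}$ is continuous, with $\hat{\mathfrak m}(0)=M$. By dominated convergence,
$$\lim_{t\to\infty}t^{(d-1)/2}\|\mathsf M_t(\mathfrak m-M\mathcal G'_{\varepsilon t})\|^2_{L^2}=CM^2\int_{\mathbb R^{d-1}}\frac{(1-e^{-\varepsilon|k|^2})^2}{(1+|k|^2)^2}\,dk\lesssim\varepsilon M^2 .$$
Subtract (4.12) from (4.11) and take the supremum over $h$. This yields
$$\limsup_{t\to\infty}t^{d/4}\|S(t)(g-g_\varepsilon)\|\lesssim|M|\varepsilon^{1/4}.$$
Lemma 4.3 with $\varphi=\mathcal G_\varepsilon$ gives $S(t)g_\varepsilon=M\mathcal G_{\varepsilon t}*W(t)+o(t^{-d/4})$. Finally, $\|\mathcal G_{\varepsilon t}*W(t)-W(t)\|\lesssim\varepsilon t^{-d/4}$ by (1.6). Let $\varepsilon\to0$. ∎

## 5. Nonlinear estimate

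### 5.1. The $L^2$–$L^\infty$ estimate and local existence

Fix $\eta>0$ with $2\eta(1+|v|)\le\nu(v)$. The next lemma is a localized version of Guo's estimate [12].

**Lemma 5.1.** *Let $f$ solve (2.5) on $[0,T]$, with $wf(0)$ and $\nu^{-1}wg$ bounded. Let $\phi(t,x)>0$ be bounded, with $|\partial_t\log\phi|\le\eta$ and $|\nabla\log\phi|\le\eta$. Put*
$$A=\|\phi(0)wf(0)\|_\infty+\|\phi\nu^{-1}wg\|_{L^\infty},\qquad\Lambda=\sup_{I\subset[0,T],\ |I|\le1}\Lambda_I(\phi f).$$
*Then $\|\phi wf\|_{L^\infty}\lesssim A+\Lambda$, with a constant independent of $T$ and $\phi$.*

*Proof.* Write $P_\gamma f=\rho\sqrt\mu$. The quantities $N=\|\phi wf\|_{L^\infty}$ and $N_\partial=\|\phi\rho\|_{L^\infty}$ are finite by Lemma 2.3. Since $\phi(t,x)\le e^{\nu s/2}\phi(t-s,x-sv)$, integration along characteristics gives
$$\phi w|f|\le2A+e^{-\nu t_{\mathbf b}/2}w\sqrt\mu\,N_\partial+\mathcal J,\tag{5.1}$$
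where
$$\mathcal J(t,x,v)=\int_0^{\min(t,t_{\mathbf b})}e^{-\nu s/2}\int\mathbf k_w(v,u)\,(\phi w|f|)(t-s,x-sv,u)\,du\,ds\lesssim N .$$
We claim that for all $R,\varepsilon>0$, at interior points and at boundary points (for outgoing $v$),
$$\int_{|v|\le R}\mathcal J\,dv\le\varepsilon N+C_{R,\varepsilon}\Lambda.\tag{5.2}$$
Indeed, the kernel $\mathbf k'$ in (2.2), and very small or very large $s$, contribute an arbitrarily small multiple of $N$. In the remaining part, $u$, $v$, $s$ and $1/s$ are bounded. The substitution $y=x-sv$, of Jacobian $s^d$, and Cauchy–Schwarz bound this part by $C\Lambda$.

Insert (5.1) into the formula for $\rho$. By (2.4) and (5.2),
$$N_\partial\le q_0N_\partial+CA+\varepsilon N+C_\varepsilon\Lambda .$$
Hence $\phi w|f|\le\mathcal J+CA+C\varepsilon N+C_\varepsilon\Lambda$. Insert this bound into the definition of $\mathcal J$. By (2.2) and (5.2), $\int\mathbf k_w(v,u)\mathcal J(\cdot,\cdot,u)\,du\le\varepsilon N+C_\varepsilon\Lambda$. Thus $N\le CA+C\varepsilon N+C_\varepsilon\Lambda$, and we take $\varepsilon$ small. ∎

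**Lemma 5.2.** *Let $f_0\in L^2$, with $\|wf_0\|_\infty$ small. Then (1.2) has a solution on $[0,2]$ with*
$$\|wf\|_{L^\infty}\lesssim\|wf_0\|_\infty,\qquad\sup_{t\le2}\|f(t)-f_0\|\lesssim\min(\|f_0\|,\|\dot f_0\|).$$
*Two solutions with small $\|wf_i\|_{L^\infty}$ satisfy*
$$\|(f_1-f_2)(t)\|\lesssim\|(f_1-f_2)(s)\|\qquad\text{for }0\le t-s\le2.\tag{5.3}$$
*A solution with small $\|wf\|_{L^\infty}$ has the uniqueness and positivity properties stated in Theorem 1.1.*

*Proof.* By (2.1), $\|\Gamma(f,h)\|_*\lesssim\|wf\|_\infty\|h\|_\nu$. Lemma 2.3 and (2.7) therefore give a contraction in $C([0,2];L^2)\cap L^2(0,2;L^2_\nu)$ on the closed set $\{\|wf\|_{L^\infty}\le C\|wf_0\|_\infty\}$. The same estimate gives (5.3). It also gives the bound on $f-f_0$, which solves (2.5) with source $\Gamma(f+f_0,f-f_0)+\dot f_0$ when $\|\dot f_0\|<\infty$.

Smallness implies $\nu[F]\ge0$. If $|F_1|\lesssim\sqrt\mu\,w^{-1}$, then the operators
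$$h\mapsto\mu^{-1/2}Q^+(F_1,\sqrt\mu h),\qquad h\mapsto\mu^{-1/2}Q^+(\sqrt\mu h,F_1),\qquad h\mapsto\mu^{-1/2}\nu[\sqrt\mu h]F_1$$
are bounded on $L^2_v$. For the first two, this holds because they are dominated by the gain part of $K$ for the Maxwellian $w^{-2}$.

The difference $h$ of $f$ and any other solution with bounded weighted norm satisfies $(\partial_t+v\cdot\nabla+\nu[F])h=\mathcal Kh$, where $\mathcal K$ is a sum of such operators. Gronwall's lemma gives $h=0$.

For positivity, let $h=F_-/\sqrt\mu$, so that $0\le h\le|f|$. Then
$$(\partial_t+v\cdot\nabla)h\le\mu^{-1/2}\big[Q^+(F_+,F_-)+Q^+(F_-,F_+)\big],\qquad h|_{\gamma_-}\le P_\gamma h .$$
Thus $\frac d{dt}\|h\|^2\lesssim\|h\|^2$, and $h=0$ if $h(0)=0$. ∎

### 5.2. Global existence and stability

For a unit interval $I$, put
$$\mathfrak e_I(f)=\sup_I\|wf\|_\infty+\|\mathbf u[f]\|_{L^2(I;L^3)}.$$

**Lemma 5.3.** *If $f$ and $h$ solve (2.5) on $I$, with arbitrary sources, then*
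$$\|\Gamma(f,h)\|^2_{L^2(I;L^2_*)}\lesssim\mathfrak e_I(f)^2D_I(h)^2+\Lambda_I(h)^2D_I(f)^2+\mathbf 1_{d=2}\,E_I(f)E_I(h)D_I(f)D_I(h).$$

*Proof.* Let $m=(\alpha,\beta,\zeta)$ be the field associated with $h$ by Proposition 3.1. Let $a$ be the density of $f$. Since $\Gamma(\sqrt\mu,\cdot)=-\frac12\mathcal L$,
$$\Gamma(f,h)=\Gamma(f,h-\Phi m)-\tfrac12\alpha\mathcal Lf+\Gamma\big(f-a\sqrt\mu,\Phi(0,\beta,\zeta)\big).$$
By (2.1) and (3.1),
$$\|\Gamma(f,h)\|_{L^2(I;L^2_*)}\lesssim\sup_I\|wf\|_\infty D_I(h)+\Lambda_I(h)D_I(f)+\big\||\mathbf u[f]|\,|(\beta,\zeta)|\big\|_{L^2(I\times\Omega)}.$$
If $d=3$, then $\sup_I\|(\beta,\zeta)\|_{L^6}\lesssim D_I(h)$ by (3.2) and Sobolev's inequality. Hölder's inequality bounds the last term.

If $d=2$, let $m_1$ be the field associated with $f$. Replacing $\mathbf u[f]$ by $\mathbf u[\Phi m_1]=(\beta_1,2\zeta_1)$ costs $O(\Lambda_I(h)D_I(f))$. Ladyzhenskaya's inequality in $\mathbb R^2$ gives $\|(\beta,\zeta)\|^2_{L^4}\lesssim E_I(h)D_I(h)$, and likewise for $(\beta_1,\zeta_1)$. This concludes the proof. ∎

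**Proof of Theorem 1.1.** Put $E=\|f_0\|$. Let $\Delta_0=E$ in case (A), and $\Delta_0=\min(E,\|\dot f_0\|)$ in case (B). In both cases
$$\Delta_0\le(E^3\Delta_0)^{1/4}\le\delta,\qquad\|\mathbf u[f_0]\|_{L^3}\lesssim\delta .$$
If $d=2$, then also $E\le\delta$. A subscript $n$ refers to the interval $I_n=[n,n+1]$.

We choose $\varepsilon_0$ small, and then $\delta\ll\varepsilon_0$. Implicit constants depend on neither. We prove the following statement by induction on $N\ge2$.

> $(H_N)$ The solution exists on $[0,N]$, and for $0\le n<N$ we have $\mathfrak e_n(f)\le\varepsilon_0$ and $E^3\|f(n+1)-f(n)\|\le\varepsilon_0^4$.

The statement $(H_2)$ follows from Lemma 5.2 and the interpolation $\|\cdot\|_{L^3}\le\|\cdot\|_{L^2}^{2/3}\|\cdot\|_{L^\infty}^{1/3}$. Assume $(H_N)$.

*Step 1: energy.* By (5.3) with $f_2=0$, we have $E_n\lesssim\|f(n)\|$. Suppose $\|f(n)\|\le E$. Since $\Lambda_n\lesssim\mathfrak e_n$, Lemma 5.3 with $h=f$ gives $\|\Gamma(f,f)\|_{L^2(I_n;L^2_*)}\lesssim\varepsilon_0D_n$. By (2.6) and $\mathbf P\Gamma=0$,
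$$\|f(n+1)\|^2+\sigma_0D_n^2\le\|f(n)\|^2.\tag{5.4}$$
By induction on $n$, this holds for all $n<N$. It follows that
$$\sum_nD_n^2\lesssim E^2,\qquad D_n^2\lesssim\|f(n)\|\,\|f(n+1)-f(n)\|,\qquad\sum_nD_n^4\lesssim\varepsilon_0^4.\tag{5.5}$$

*Step 2: differences.* Let $f_1,f_2$ be two solutions that satisfy these bounds on an interval $J$ with integer endpoints. Their difference $h$ solves (2.5) with source $g=\Gamma(f_1,h)+\Gamma(f_2,h)$. Put $X=E_J(h)+D_J(h)$. By Lemma 5.3 and Cauchy–Schwarz,
$$\|g\|^2_{L^2(J;L^2_*)}\lesssim\varepsilon_0^2X^2+\sum_{i=1,2}\Big[\Big(\sum_n\Lambda_n(h)^4\Big)^{1/2}\Big(\sum_nD_n(f_i)^4\Big)^{1/2}+\mathbf 1_{d=2}\,\delta X^2\Big(\sum_nD_n(f_i)^2\Big)^{1/2}\Big].$$
By Corollary 3.2(a) and (5.5), the right side is $\lesssim\varepsilon_0^2X^2$. Hence it can be absorbed in (2.7). Using (5.3) to reach non-integer initial times, we conclude that
$$\|h(t)\|\lesssim\|h(s)\|\qquad\text{for all }s\le t\text{ in }J.\tag{5.6}$$

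*Step 3: improved bounds.* Apply (5.6) to $f_1=f(\cdot+1)$ and $f_2=f$. This gives $\|f(t+1)-f(t)\|\lesssim\Delta_0$ on $[0,N-1]$. By (5.5) and Corollary 3.2(b),
$$D_n\lesssim(E\Delta_0)^{1/2}\le\delta,\qquad\Lambda_n\lesssim(E^3\Delta_0)^{1/4}\le\delta .$$
Apply Lemma 5.1 with $\phi=e^{\eta t}$, and absorb $\Gamma(f,f)$ by (2.1). We obtain
$$\|wf(t)\|_\infty\lesssim e^{-\eta t}\|wf_0\|_\infty+\sup_{n<t}e^{-\eta(t-n)}\Lambda_n\lesssim\delta.\tag{5.7}$$
If $d=2$, interpolation gives $\|\mathbf u[f]\|_{L^3}\lesssim\delta$. If $d=3$, split $f=\Phi m+(f-\Phi m)$ on $I_n$. Interpolate the first part between $L^2$ and $L^6$, and the second between $L^2$ and $L^\infty$. This gives
$$\|\mathbf u[f]\|_{L^2(I_n;L^3)}\lesssim(ED_n)^{1/2}+D_n^{2/3}\delta^{1/3}\lesssim\delta .$$

*Step 4: continuation.* By Lemma 5.2, the solution extends to $I_N$ with $\|wf\|_\infty\lesssim\delta$. By (5.3), $\|f(t+1)-f(t)\|\lesssim\Delta_0$ on $I_{N-1}$. Therefore
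$$\mathfrak e_N\lesssim\delta+\mathfrak e_{N-1}+\Delta_0^{2/3}\delta^{1/3}\lesssim\delta,\qquad E^3\|f(N+1)-f(N)\|\lesssim\delta^4 .$$
The constants do not depend on $N$, so $(H_{N+1})$ holds. This proves global existence and (1.3). Estimate (1.5) is (5.6). Uniqueness and positivity follow from Lemma 5.2.

*Step 5: decay.* By (5.3), (5.4) and Corollary 3.2(a),
$$\int_s^\infty\|f(t+1)-f(t)\|^2dt\lesssim\|f(s)\|^2 .$$
By (5.6), the integrand is nonincreasing up to a constant factor. Hence $\|f(t+1)-f(t)\|\lesssim(1+t)^{-1/2}\|f(t/2)\|$. From (5.5) and Corollary 3.2(b), we deduce
$$D_n\lesssim(1+n)^{-1/4}\|f(n/2)\|,\qquad\Lambda_n\lesssim(1+n)^{-1/8}\|f(n/2)\|.\tag{5.8}$$
Together with (5.7), this proves the $L^\infty$ bound in (1.4).

Finally, (2.7) gives
$$\|f(t)-S(t-n)f(n)\|^2\lesssim\sum_{j\ge n}D_j^2\qquad\text{for }t\ge n.$$
Let $t\to\infty$, using Proposition 4.1, and then let $n\to\infty$. This shows that $\|f(t)\|\to0$. ∎

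### 5.3. Leading order asymptotic behavior in the half-space

**Proof of Theorem 1.2.** The hypothesis implies (A) and $\|\langle x_d\rangle f_0\|_Z\lesssim\delta_*$. Define
$$X(t)=\sup_{s\le t}(1+s)^{d/4}\|f(s)\|,\qquad y_z(t)=\|e^{-\eta|x-z|}wf(t)\|_\infty\quad(z\in\mathbb Z^d).$$
Apply Lemma 5.1 with $\phi=e^{\eta t-\eta|x-z|}$, and absorb $\Gamma(f,f)$ as before. This gives
$$y_z(t)^2\lesssim e^{-2\eta t}\delta_*^2\langle z\rangle^{-8}+\int_0^te^{-2\eta(t-s)}\|e^{-\eta|x-z|}f(s)\|^2\,ds .$$
We sum this in two ways: over all $z$, and over $z'$ with $z_d$ fixed. For the second sum we use (5.8), which also holds for slabs by Corollary 3.2(b). The results are
$$\sum_zy_z^2\lesssim(\delta_*+X)^2(1+t)^{-d/2},\qquad\sup_{z_d}\sum_{z'}y_z^2\lesssim(\delta_*+X)^2(1+t)^{-d/2-1/4}.$$
On the unit cube centered at $z$, we have $|\Gamma(f,f)|\lesssim\nu w^{-1}y_z^2$ by (2.1). Therefore
$$\|\Gamma(f,f)(t)\|_Z\lesssim\Big(\sum_{z_d}\Big(\sum_{z'}y_z^2\Big)^2\Big)^{1/2}\lesssim(\delta_*+X(t))^2(1+t)^{-d/2-1/8}.\tag{5.9}$$
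The exponent $d/2+1/8$ exceeds $1$ in both dimensions. Apply Proposition 4.4 to Duhamel's formula
$$f(t)=S(t)f_0+\int_0^tS(t-s)\Gamma(f,f)(s)\,ds .$$
This gives $X\lesssim\delta_*+(\delta_*+X)^2$. Since $X$ is continuous and $X(0)\lesssim\delta_*$, we conclude that $X\lesssim\delta_*$.

The part of the integral over $[t/2,t]$ is $O(t^{-d/4}\,t^{7/8-d/2})=o(t^{-d/4})$. For $s\le t/2$, Proposition 4.4(b) shows that $t^{d/4}\|S(t-s)\Gamma(f,f)(s)\|$ is bounded by a multiple of the integrable function in (5.9), and tends to zero for each fixed $s$. By dominated convergence, the whole integral is $o(t^{-d/4})$. Proposition 4.4(a) now gives
$$\|f(t)-MW(t)\|=o(t^{-d/4}).$$

Finally, $e_+\perp e_-$ and $|e_\pm|^2=10/3$. By Plancherel's theorem and reflection symmetry, the norm of $W$ over the half-space is
$$\|W(t)\|^2=\tfrac12(2\pi)^{-d}\cdot\tfrac{20}3\int_{\mathbb R^d}e^{-2\kappa|\xi|^2t}\,d\xi=\tfrac{10}3(8\pi\kappa t)^{-d/2}.$$
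This proves the last assertion. ∎

## Appendix A. Traces and the proof of Lemma 2.3

Fix $v$, and apply the area formula to the projection of $\partial\Omega$ along $v$. Almost every line parallel to $v$ meets $\partial\Omega$ in a locally finite set, at whose points $n$ exists and $n\cdot v\ne0$. Along characteristics that leave the boundary, $dx\,dv=|n\cdot v|\,dS\,dv\,ds$. The map $(x,v)\mapsto(x_{\mathbf b},v)$, from $\gamma_+\cap\{t_{\mathbf b}<\infty\}$ into $\gamma_-$, is injective and preserves $|n\cdot v|\,dS\,dv$. Integration along lines therefore defines the traces and proves Green's formula.

Let $J=[0,T]$, $\lambda\ge0$ and $\tilde\nu=\nu+\lambda$. The solution of $(\partial_t+v\cdot\nabla+\tilde\nu)f=g$ with incoming data $\rho\sqrt\mu$ is
$$f=\mathbf 1_{t\le t_{\mathbf b}}e^{-\tilde\nu t}f_0(x-tv,v)+\mathbf 1_{t>t_{\mathbf b}}e^{-\tilde\nu t_{\mathbf b}}\rho(t-t_{\mathbf b},x_{\mathbf b})\sqrt\mu+\int_0^{\min(t,t_{\mathbf b})}e^{-\tilde\nu s}g(t-s,x-sv,v)\,ds .$$
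If $\rho\in L^2(J\times\partial\Omega)$, Green's formula shows that $f\in C(J;L^2)\cap L^2(J;L^2_\nu)$, with square integrable traces. The diffuse boundary condition is the equation $\rho=\mathcal T\rho+\rho^0$, where $\rho^0\in L^2$ is the outgoing flux of the solution with zero inflow, and
$$\mathcal T\rho(t,x)=\int\mathbf 1_{t>t_{\mathbf b}}e^{-\tilde\nu t_{\mathbf b}}\rho(t-t_{\mathbf b},x_{\mathbf b})\,d\sigma_x(u).$$
A contraction of this kind is used for a flat channel in [3]. Here $\|\mathcal T\|_{L^\infty\to L^\infty}\le q_0$ by (2.4), and $\|\mathcal T\|_{L^1\to L^1}\le1$ by measure preservation. Hence $\|\mathcal T\|_{L^2\to L^2}\le\sqrt{q_0}<1$. So $\rho$ exists and is unique in $L^2$. If $wf_0$ and $\nu^{-1}wg$ are bounded, then so are $\rho$ and $wf$.

For $f_0=0$, the map $g\mapsto f$ has norm $O(1/\lambda)$ in $L^2_{t,x,v}$, by the energy identity. It has norm $O(1/\lambda)$ in the $w$-weighted $L^\infty$ space, by the formula above. The operator $K$ is bounded in both spaces. For large $\lambda$, a Neumann series therefore solves the equation for $e^{-\lambda t}f$ with $K$ included, and gives the stated bounds. Finally, (2.6) follows from Green's formula and
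$$|f|^2_{\gamma_+}-|f|^2_{\gamma_-}=|(I-P_\gamma)f|^2_{\gamma_+}.$$
It implies uniqueness. ∎
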